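# Nonlinear Wick–Itô equations driven by fractional Brownian motion: global existence, non-uniqueness and entropy selection

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the scalar equation $dX=b(X)\,dt+\sigma(X)\,d^\diamond B$, where $B$ is a fractional Brownian motion, the integral is the Wick–Itô (Skorokhod) integral, and $\sigma$ is nonlinear. We prove global existence for every Hurst parameter $H\in(0,1)$ and every integrable, possibly anticipating, initial value. Uniqueness fails: for $H\neq\frac12$ there can be infinitely many bounded adapted solutions with smooth coefficients and a constant initial value. An entropy inequality restores uniqueness. For $H>\frac12$ the selected solution can lose Malliavin differentiability in finite time, and then no global classical solution exists. The selected solution is the limit of Wick–Wong–Zakai approximations and, for $H>\frac12$, of a discrete Wick scheme on binary random walks.

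## 1. Introduction

Consider

$$X_t=X_0+\int_0^t b(X_s)\,ds+\int_0^t\sigma(X_s)\,d^\diamond B_s. \tag{1}$$

The Wick–Itô integral [DHP] has mean zero, which makes (1) the natural fractional analogue of Itô's equation. Picard iteration fails for (1), because the norm of the integral involves the Malliavin derivative of the integrand. The best previous results known to us are the following.

* **Linear $\sigma$.** Global existence and uniqueness are due to Buckdahn [Bu2] for $H=\frac12$ with anticipating data, and to Mishura [Mi] and Jien and Ma [JM] for fractional noise.
* **Nonlinear $\sigma$, $H=\frac12$.** For a Fréchet differentiable anticipating $X_0$, Buckdahn [Bu1] obtained a solution up to a random time, and a global one under additional conditions.
* **Nonlinear $\sigma$, $H>\frac12$.** Hu [Hu] observed that (1) is a hyperbolic equation in infinitely many variables, and solved it by characteristics up to a random time. We know of no general existence theorem for $H<\frac12$.
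* **Approximation.** Bender and Parczewski [BP] proved convergence of discrete Wick difference equations for linear systems with $H>\frac12$. The Wick–Wong–Zakai theorems in [HØ, Sc] and the schemes in [ELS] also require a linear $\sigma$.

We settle global existence and uniqueness for (1) by treating it as a scalar conservation law on Gaussian space. Several ideas are borrowed: entropy solutions and doubling of variables [Kr, Ku], their formulation by comparison with test functions [Po, PS], and the Doss–Sussmann representation [Do, Su]. The main new steps are a variation estimate that is uniform in the dimension (Proposition 4) and a comparison estimate that absorbs the rough part of the noise into the flow of $\sigma$ (Proposition 6). We do not treat systems or the regularity of sample paths.

## 2. Results

Let $W$ be an isonormal Gaussian process over a separable Hilbert space $\mathcal H$, generating the $\sigma$-field of $\Omega$. Let $B_t=W(h_t)$, where

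$$h_0=0,\qquad |h_t-h_s|^2=\rho(t-s),\qquad \rho(t)=|t|^{2H}.$$

We write $D$ for the Malliavin derivative, $D_g=\langle D\,\cdot\,,g\rangle$, $\delta$ for the divergence, and $L=-\delta D$; see [Nu]. Put $\langle x\rangle=\sqrt{1+x^2}$. Throughout we assume:

**(A)** $b$ is Lipschitz with constant $\ell$. The function $\sigma$ is $C^2$, $\sigma'$ is bounded, and for some $\theta\in[0,1]$ we have $|\sigma(x)|\le C\langle x\rangle^{\theta}$ and $|\sigma''(x)|\le C\langle x\rangle^{-\theta}$.

This covers every $\sigma\in C_b^2$, every affine $\sigma$, and $\sqrt{1+x^2}$.

The *path* of $g\in\mathcal H$ is $g(t)=\langle g,h_t\rangle$. Call $g$ *admissible* on an interval if its path is absolutely continuous there. The vectors $h_r$, and all vectors orthogonal to them, are admissible, so admissible vectors are dense. For $F=f(W(g_1),\dots,W(g_q))$ with $f\in C_b^\infty$ and admissible $g_j$, put

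$$\nabla_rF=\sum_j\partial_jf(W(g_1),\dots,W(g_q))\,\dot g_j(r).$$

**Definition.** A process $X\in C([0,T];L^1(\Omega))$ is a *solution* of (1) if, for all $s\le t$ and all such $F$ with vectors admissible on $[s,t]$,

$$E[F(X_t-X_s)]=\int_s^tE\big[F\,b(X_r)+\sigma(X_r)\nabla_rF\big]\,dr. \tag{2}$$

This is the duality relation that defines the Skorokhod integral. For $H<\frac12$ it is an extended divergence, as in [CN].

Let $\varphi$ be the flow of $\sigma$, so that $\partial_w\varphi(w,x)=\sigma(\varphi(w,x))$ and $\varphi(0,x)=x$. A *test process* on $[s,t]$ is

$$Y_r=\varphi(B_r,Z_r),\qquad Z_r=z(r,W(g_1),\dots,W(g_q)),$$

with $z\in C_b^\infty$ and $g_j$ admissible on $[s,t]$. Its *drift* is

$$A_r=\varphi_x(B_r,Z_r)\big(\partial_rZ_r+\sigma'(Y_r)\nabla_rZ_r\big)+\tfrac12\dot\rho(r)\,(\sigma\sigma')(Y_r). \tag{3}$$

The name comes from the Gaussian Itô formula, which gives $dY=A\,dt+\sigma(Y)\,d^\diamond B$.

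Let $\Gamma(x,v)=v\operatorname{sgn}x$ for $x\ne0$ and $\Gamma(0,v)=|v|$, and put $[U,V]=E\,\Gamma(U,V)$.

**Definition.** A solution $X$ is an *entropy solution* if, for all $s\le t$ and all test processes on $[s,t]$,

$$E|X_t-Y_t|\le E|X_s-Y_s|+\int_s^t[X_r-Y_r,\;b(X_r)-A_r]\,dr. \tag{4}$$

Informally, Tanaka's formula for $X-Y$ contains no positive local time.

**Theorem 1 (well-posedness).** *Let $H\in(0,1)$, $T>0$ and $X_0\in L^1(\Omega)$. Then (1) has exactly one entropy solution on $[0,T]$. Moreover:*

*(a) Two entropy solutions satisfy $E(X_t-\tilde X_t)^+\le e^{\ell t}E(X_0-\tilde X_0)^+$.*

*(b) Let $\mathcal K\subset\mathcal H$ be a closed subspace containing $h_s$ for all $s\le t$. If $X_0$ is measurable with respect to $W|_{\mathcal K}$, so is $X_t$. In particular, $X$ is adapted when $X_0$ is constant.*

*(c) If $\sigma$ and $X_0$ are bounded, then $\sup_tEX_t^2<\infty$. If also $H\ge\frac12$, then (1) holds with the ordinary $L^2$ Skorokhod integral.*

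*(d) Let $X_0$ be constant and let $B^n$ be the $n$-th partial sum of the series (8) below. As $\varepsilon\downarrow0$, the solutions of*

$$\partial_tu=b(u)+\sigma(u)\diamond\dot B^n_t+\varepsilon Lu,\qquad u(0)=X_0,$$

*converge in $C([0,T];L^1)$ to a limit $X^n$, and $\sup_{t\le T}E|X_t-X^n_t|\le Cn^{-H}$.*

The next results show why an entropy condition is needed. They use the following hypothesis, satisfied for instance by $\sigma(x)=\sin\pi x$.

**(Z)** $b=0$, $\sigma(0)=\sigma(1)=0$, $\sigma>0$ on $(0,1)$, and $X_0=x_0\in(0,1)$.

**Theorem 2 (non-uniqueness).** *Assume (Z). For every $H\in(0,1)$ and $T>0$, equation (1) has infinitely many $[0,1]$-valued solutions on $[0,T]$. If $H\neq\frac12$, infinitely many of them are adapted.*

For $H>\frac12$, call a solution *regular* if $X_t\in\mathbb D^{1,1}$ for a.e. $t$ and its derivative has a measurable kernel, $D_gX_t=\int_0^TD_sX_t\,\dot g(s)\,ds$ for $g$ with smooth path, such that

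$$\int_0^T\!\!\int_0^TE|D_sX_t|\,|t-s|^{2H-2}\,ds\,dt<\infty .$$

This is the usual trace condition for writing the Wick–Itô integral as a pathwise integral minus a correction.

**Theorem 3 (classical solutions and their breakdown).** *Let $H>\frac12$ and let $\sigma$ be bounded.*

*(a) Every regular solution is the entropy solution.*

*(b) Assume (Z) and $\sigma'(0)\sigma'(1)\ne0$. For all large $T$ there is no regular solution on $[0,T]$, and the entropy solution satisfies $X_t\notin\mathbb D^{1,1}$ on a set of times of positive measure.*

Finally we return to the setting of [BP]. Let $H>\frac12$, $T=1$, $\mathcal H=L^2(0,1)$, and, with the usual normalizing constant $c_H$,

$$h_t(s)=1_{s<t}\,c_H(H-\tfrac12)\,s^{1/2-H}\int_s^tr^{H-1/2}(r-s)^{H-3/2}\,dr .$$

Let $\zeta_1,\dots,\zeta_N$ be independent symmetric signs, and let $E_i$ denote averaging over $\zeta_i$. Put

$$g^i=\sqrt N\int_{(i-1)/N}^{i/N}g,\qquad W^N(g)=\sum_ig^i\zeta_i .$$

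Sottinen's walk is $\hat B_l=W^N(h_{l/N})$. Write $\hat B_l-\hat B_{l-1}=\sum_id_{l,i}\zeta_i$. The discrete Wick product satisfies $F\diamond_N\zeta_i=\zeta_iE_iF$. With $\Lambda=\|\sigma'\|_\infty$ and $\hat X_0=x_0\in\mathbb R$, define

$$\hat X_l=\hat X_{l-1}+\frac{b(\hat X_{l-1})}N+\sigma(\hat X_{l-1})\diamond_N(\hat B_l-\hat B_{l-1})+\Lambda\sum_id_{l,i}\,(E_i\hat X_{l-1}-\hat X_{l-1}). \tag{5}$$

This is the nonlinear form of the scheme in [BP], with a Lax–Friedrichs term added.

**Theorem 4 (discrete Wick scheme).** *As $N\to\infty$, the finite-dimensional distributions of $(\hat B_{\lfloor Nt\rfloor},\hat X_{\lfloor Nt\rfloor})$ converge to those of $(B_t,X_t)$, where $X$ is the entropy solution with $X_0=x_0$.*

## 3. Preliminaries

**The flow.** We have $\varphi_x(w,x)=\exp\int_0^w\sigma'(\varphi(y,x))\,dy$ and $\sigma(\varphi)=\varphi_x\,\sigma(x)$. The ratio $\langle\varphi\rangle/\langle x\rangle$ lies between $e^{-C|w|}$ and $e^{C|w|}$, and $\sigma\sigma''$ is bounded. Integrating in $w$ gives

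$$\frac{|\varphi-x|}{\langle x\rangle}+|\varphi_x-1|+\langle x\rangle^\theta|\varphi_{xx}|+|\sigma'(\varphi)-\sigma'(x)|\le C|w|e^{C|w|}. \tag{6}$$

**Stability.** The function $\Gamma$ is upper semicontinuous. It is subadditive and 1-Lipschitz in $v$, and $|\Gamma(x,v)|\le|v|$. By Fatou's lemma, (4) is therefore preserved when $X,Y$ converge in $C([s,t];L^1)$ and $A$ converges in $L^1(dt\,dP)$.

Since $\Gamma(x-y,b(x)-a)\le\ell|x-y|+\Gamma(x-y,b(y)-a)$, inequality (4) for all $s\le t$ implies

$$e^{-\ell t}E|X_t-Y_t|\le E|X_0-Y_0|+\int_0^te^{-\ell s}\,[X_s-Y_s,\;b(Y_s)-A_s]\,ds. \tag{7}$$

This inequality is stable in the same way.

**Enlarging $\mathcal H$.** If (2), (4) or (7) holds over $\mathcal H$, it holds over $\mathcal H\oplus\mathcal H'$. To see this, freeze the additional independent Gaussian variables and then integrate over them.

**A trigonometric expansion.** Expansions of the following kind appear in [Nd]. Put $\omega_j=\pi j/T$.

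**Lemma 1.** *There are $c_j\ge0$ such that the functions $\rho_n(t)=c_0t^2+\sum_{j=1}^nc_j(1-\cos\omega_jt)$ satisfy, on $[-T,T]$,*

$$0\le\rho-\rho_n\le Cn^{-2H},\qquad\|\dot\rho-\dot\rho_n\|_{L^1}\le Cn^{-H}.$$

*If $H>\frac12$, then $\dot\rho_n\to\dot\rho$ uniformly, $|\ddot\rho_n(t)|\le C|t|^{2H-2}$, and $\ddot\rho_n\to\ddot\rho$ a.e.*

*Proof.* Take $c_0=0$ if $H\le\frac12$. Otherwise take $c_0=HT^{2H-2}$, so that the derivative of $\rho-c_0t^2$ vanishes at $0$ and $T$. Let $-c_j$ be the cosine coefficients of $\rho-c_0t^2$. Integrate by parts once if $H\le\frac12$ and three times if $H>\frac12$. This gives

$$c_j=C_{H,T}\,j^{-1-2H}\int_0^{\pi j}y^{\alpha}\sin y\,dy,\qquad C_{H,T}>0,$$

with $\alpha=2H-1$ in the first case and $\alpha=2H-3$ in the second. Since $y^\alpha$ is nonincreasing, these integrals are nonnegative and bounded. As $\rho(0)=0$, the first estimate follows.

For $H\le\frac12$, the periodic extension of $\dot\rho$ has $L^1$ modulus of continuity $O(\tau^{2H})$. Jackson's theorem and the logarithmic bound on Lebesgue constants give $\|\dot\rho-\dot\rho_n\|_1\le Cn^{-2H}\log(n+1)$. For $H>\frac12$, Parseval's identity gives the bound $Cn^{1/2-2H}$. Both are $O(n^{-H})$.

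Let $H>\frac12$. Then $\sum c_j\omega_j<\infty$, so $\dot\rho_n$ converges uniformly. Also $c_j\omega_j^2=C'j^{1-2H}+O(j^{-2})$. Split the sum for $\ddot\rho_n(t)$ at $j\approx1/|t|$ and apply Abel summation to the tail. This gives the bound on $\ddot\rho_n$ and convergence for $t\neq0$. Dominated convergence identifies the limit. ∎

By comparing inner products and enlarging $\mathcal H$, we may assume that there are orthonormal vectors $e_j$, $j\in\mathbb Z$, with

$$h_t=\sqrt{c_0}\,t\,e_0+\sum_{j\ge1}\sqrt{c_j/2}\,\big(\sin(\omega_jt)\,e_j+(1-\cos\omega_jt)\,e_{-j}\big),\qquad 0\le t\le T. \tag{8}$$

The enlargement is removed in Section 6. Let $\mathcal H_n$ be spanned by the $e_j$ with $|j|\le n$ and the first $n$ vectors, if any, of an orthonormal basis of $\{e_j\}^\perp$. Let $h^n_t$ be the projection of $h_t$ on $\mathcal H_n$, and put $B^n_t=W(h_t^n)$. Then

$$\langle\dot h^n_t,h_s\rangle=\tfrac12\big(\dot\rho_n(t)-\dot\rho_n(t-s)\big). \tag{9}$$

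"At level $m$" means that $B,\rho$ are replaced by $B^m,\rho_m$ and that test vectors lie in $\mathcal H_m$. The paths of such vectors are unchanged. Level $\infty$ is the original problem.

**Lemma 2.** *If $g$ is admissible on $[s,t]$ and $s<s'<t'<t$, there are $g_i\in\bigcup_n\mathcal H_n$ with $g_i\to g$ in $\mathcal H$ and $\dot g_i\to\dot g$ in $L^1(s',t')$.*

*Proof.* Use the series (8) to extend all paths to $\mathbb R$. Let $\chi_\tau$ be an even smooth mollifier supported in $[-\tau,\tau]$. Define $g^\tau$ by multiplying the $e_{\pm j}$ coordinates of $g$ by $\hat\chi_\tau(\omega_j)$. Then $g^\tau\to g$, and the path of $g^\tau$ is $\chi_\tau*g$ plus a constant. So the derivatives converge in $L^1(s',t')$. For fixed $\tau$, the paths of the projections of $g^\tau$ on $\mathcal H_n$ converge in $C^1$, because $\hat\chi_\tau$ decays rapidly. ∎

By stability and continuity in time, it therefore suffices to verify (2) and (4) for vectors in $\bigcup_n\mathcal H_n$.

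## 4. The viscous equation

Fix $u_0$, a $C_b^\infty$ function of the Gaussian coordinates of some $\mathcal H_{n_0}$. Let $n\ge n_0$ and $\varepsilon\in(0,1]$. Identify $\mathcal H_n$ with $\mathbb R^d$, with standard Gaussian vector $\xi$, and write $k_t=\dot h_t^n$. All Sobolev spaces refer to Gaussian measure. Here

$$f\diamond\dot B^n_t=\delta(fk_t)=f\,k_t\cdot\xi-k_t\cdot Df,\qquad L=\Delta-\xi\cdot D .$$

Consider

$$\partial_tu=\delta(\sigma(u)k_t)+b(u)+\varepsilon Lu,\qquad u(0)=u_0. \tag{10}$$

This equation has a unique solution with $u\in L^\infty(0,T;W^{2,p})$ and $\partial_tu\in L^\infty(0,T;L^p)$ for all $1<p<\infty$. We recall the argument, in which constants may depend on $n,\varepsilon,p$.

Mehler's formula shows that $De^{\varepsilon tL}$, and by duality $e^{\varepsilon tL}\delta$, have norm at most $Ct^{-1/2}$ on $L^p$. Hence the Picard iterates in Duhamel's formula converge in $C([0,T];L^p)$. The nonlinearity $\mathcal N(u)=\delta(\sigma(u)k_t)+b(u)$ satisfies

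$$\|\mathcal N(u)\|_p\le C(1+\|u\|_{1,p}),\qquad\|\mathcal N(u)\|_{1,p}\le C(1+\|u\|_{2,p}+\|u\|_{1,2p}^2).$$

Gronwall's inequality with kernel $t^{-1/2}$ bounds the iterates first in every $W^{1,p}$ and then in every $W^{2,p}$. The equation then bounds $\partial_tu$.

**Lemma 3.** *Suppose $w\in L^2(0,T;W^{1,2})$ solves $\partial_tw=\delta(\alpha wk_t)+\varepsilon Lw+f$ weakly, with $\alpha$ bounded and $f\in L^2(dt\,dP)$. Then*

$$\tfrac d{dt}E|w|\le E[f\operatorname{sgn}w],\qquad\tfrac d{dt}Ew=Ef .$$

*Proof.* For $\beta_\tau(x)=\sqrt{x^2+\tau}$,

$$\tfrac d{dt}E\beta_\tau(w)=E[w\beta_\tau''(w)\,\alpha\,k_t\cdot Dw]-\varepsilon E[\beta_\tau''(w)|Dw|^2]+E[\beta_\tau'(w)f].$$

The function $x\beta_\tau''(x)$ is bounded by $1$ and tends to $0$ pointwise. Integrate in time and let $\tau\to0$. Testing against $1$ gives the second identity. ∎

Applied to the difference of two solutions of (10), the lemma gives

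$$E(u(t)-\tilde u(t))^+\le e^{\ell t}E(u_0-\tilde u_0)^+. \tag{11}$$

Define $\eta$ by $\eta''(x)=\langle x\rangle^{-\theta}$ and $\eta(0)=\eta'(0)=0$. Since $\eta'$ is concave on $[0,\infty)$, we have $|x\eta'(x)|\le2\eta(x)$. Together with (A), this gives

$$|\sigma|\eta''\le C,\qquad|\sigma''|\le C\eta'',\qquad\langle x\rangle\big(1+\log\langle x\rangle+|\eta'(x)|\big)\le C(1+\eta(x)). \tag{12}$$

Put

$$M_0=1+E\eta(u),\qquad M_1=E|k_t\cdot Du|,\qquad M_2=\varepsilon E[\eta''(u)|Du|^2],\qquad M=M_0+M_1+M_2 .$$

From now on, $C$ depends only on $H,T,b,\sigma,u_0$ unless further dependence is indicated.

**Proposition 4.** *Uniformly in $n$ and $\varepsilon$,*

$$\sup_{t\le T}M_0(t)+\int_0^TM(t)\,dt\le C, \tag{13}$$

$$E|D_gu(t)|\le C\Big(E|D_gu_0|+\sup_{s\le t}|g(s)|\Big)\qquad\text{for all }g\in\mathcal H_n. \tag{14}$$

*Proof.* Test (10) against $\eta'(u)$. By (12),

$$\dot M_0+M_2=E[\eta''(u)\sigma(u)\,k_t\cdot Du+\eta'(u)b(u)]\le C(M_0+M_1).$$

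Gronwall's inequality gives

$$M_0(t)+\int_0^tM\le C\,Q(t),\qquad Q(t):=1+\int_0^tM_1. \tag{15}$$

Fix $g\in\mathcal H_n$. We have $g\cdot k_t=\dot g(t)$ and $D_gL=LD_g-D_g$. With all coefficients evaluated at $u$, the following hold weakly:

$$\begin{aligned}
\partial_tD_gu&=\delta(\sigma'D_gu\,k_t)+\varepsilon LD_gu+\dot g(t)\,\sigma+(b'-\varepsilon)D_gu,\\
\partial_t\sigma(u)&=\delta(\sigma'\sigma\,k_t)+\varepsilon L\sigma(u)+\sigma\sigma''\,k_t\cdot Du+\sigma'b-\varepsilon\sigma''|Du|^2 .
\end{aligned}$$

The term containing $\dot g$ cancels in the equation for $U=D_gu-g(t)\sigma(u)$:

$$\partial_tU=\delta(\sigma'Uk_t)+\varepsilon LU+(b'-\varepsilon)U+g(t)\big[(b'-\varepsilon)\sigma-\sigma'b-\sigma\sigma''\,k_t\cdot Du+\varepsilon\sigma''|Du|^2\big].$$

By (12), the expression in square brackets has $L^1$ norm at most $CM(t)$. Lemma 3 and Gronwall's inequality give

$$E|D_gu(t)|\le C\Big(E|D_gu_0|+|g(t)|M_0(t)+\int_0^t|g(s)|M(s)\,ds\Big). \tag{16}$$

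Now fix $t$ and take $g=k_t$, whose path is (9). Since $u_0$ depends only on the coordinates of $\mathcal H_{n_0}$, we have $E|D_{k_t}u_0|\le C|\dot h^{n_0}_t|\le C$. By (15) and (16),

$$M_1(t)\le C\Big(1+|\dot\rho_n(t)|\,Q(t)+\int_0^t|\dot\rho_n(t-s)|M(s)\,ds\Big).$$

Integrate over $[0,\tau]$ and use (15) again:

$$Q(\tau)\le C+C\int_0^\tau\big(|\dot\rho_n(t)|+|\dot\rho_n(\tau-t)|\big)\,Q(t)\,dt .$$

The functions $\dot\rho_n$ are uniformly integrable by Lemma 1, and $Q$ is finite and nondecreasing. So there is $\tau_0>0$, independent of $n$ and $\varepsilon$, with

$$Q(\tau)\le C+\tfrac12Q(\tau)+C\,Q((\tau-\tau_0)^+).$$

Finitely many iterations give $Q(T)\le C$. Now (15) and (16) give the claims. ∎

We shall use the following consequence of (12), (13) and the inequality $xy\le x\log x+e^y$ for $x\ge1$, $y\ge0$. For any random variable $V$ and any $\kappa>0$,

$$E[\langle u(t)\rangle|V|]\le\kappa\,\big(C+Ee^{|V|/\kappa}\big). \tag{17}$$

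**Lemma 5.** *For fixed $n$, the solutions of (10) are relatively compact in $C([0,T];L^1)$. Every limit point $X^n$ as $\varepsilon\to0$ is an entropy solution at level $n$.*

*Proof.* By (13) and (14), the functions $u(t)$ are uniformly integrable and bounded in $W^{1,1}$. By Rellich's theorem they lie in a fixed compact subset of $L^1$. For $F\in C_c^\infty$, the maps $t\mapsto E[Fu(t)]$ are uniformly Lipschitz, and such $F$ determine the topology of that compact set. The Arzelà–Ascoli theorem gives compactness.

Equation (2) passes to the limit, since $\varepsilon E[uLF]\to0$ by (17).

A test process at level $n$ satisfies $\partial_tY=\delta(\sigma(Y)k_t)+A$, by the chain rule and the identity $k_t\cdot h^n_t=\frac12\dot\rho_n(t)$. Apply Lemma 3 to $w=u-Y$, with $f=b(u)-A+\varepsilon LY$. This gives (4) for $u$ up to an error $O(\varepsilon)$. Stability gives (4) for $X^n$. ∎

## 5. The comparison estimate

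**Proposition 6.** *Let $n_0\le n\le m\le\infty$ with $n$ finite, and fix $t\le T$. Let $X$ be a measurable process, possibly defined on an extension of the probability space, with $X_0\in L^1$. Suppose (7) holds at time $t$ and level $m$ for all test processes with vectors in $\mathcal H_n$. Then every limit point $X^n$ from Lemma 5 satisfies*

$$E|X_t-X^n_t|\le e^{\ell t}E|X_0-u_0|+Cn^{-H}.$$

*If $m=n$, the last term can be omitted.*

*Proof.* Put $r_s=B^m_s-B^n_s$. This Gaussian variable is independent of $\xi$ and has variance $v(s)=\rho_m(s)-\rho_n(s)$. By Lemma 1,

$$\kappa_{n,m}:=\sup_s\sqrt{v(s)}+\|\dot v\|_{L^1}\le Cn^{-H},\qquad\kappa_{n,n}=0 .$$

*Step 1: more test processes.* Inequality (7) extends to every $Z$ in the space $W^{1,2}$ of the variables $(s,\xi)$. Indeed, $C_b^\infty$ is dense in this space, which embeds in $C([0,T];L^2)$. Moreover $\varphi_x(w,\cdot)\le e^{C|w|}$ and $\sigma\sigma'$ is Lipschitz. So $Y$ and $A$ converge along an approximating sequence as stability requires.

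Suppose $y(s,\xi)$ and its first derivatives lie in every $L^p(ds\,dP)$, $p<\infty$. Take $Z=\varphi(-B^n,y)$, so that

$$Y=\varphi(B^m,Z)=\varphi(r,y).$$

Put $J=\varphi_x(r,y)$ and $J_0=\varphi_x(B^n,Z)$. Then $\varphi_x(B^m,Z)=JJ_0$ and $\sigma(Y)=J\sigma(y)$. Differentiating $y=\varphi(B^n,Z)$ gives

$$\partial_sy=\sigma(y)\,k\cdot\xi+J_0\,\partial_sZ,\qquad k\cdot Dy=\tfrac12\dot\rho_n\,\sigma(y)+J_0\,\nabla_sZ .$$

Substituting into (3), we find that the drift of $Y$ at level $m$ is

$$A=J\Big\{\partial_sy-\delta(\sigma(y)k)+\big(\sigma'(Y)-\sigma'(y)\big)\,k\cdot Dy+\tfrac12\dot v\,\sigma(y)\sigma'(Y)\Big\}. \tag{18}$$

*Step 2: doubling the variables.* Fix $\lambda\in(0,1)$ and put $c=\sqrt{1-\lambda^2}$. For $a\in\mathbb R^d$, set

$$\xi^a=c\xi+a,\qquad y=u(s,\xi^a),\qquad p=(Du)(s,\xi^a).$$

For fixed $a$, the law of $\xi^a$ has a bounded density with respect to that of $\xi$, so Step 1 applies.

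We average over $a$ with the law $\mu=N(0,\lambda^2I)$ and write $\mathbf E$ for the joint expectation. Under $\mathbf E$, the vector $\xi^a$ is standard Gaussian and independent of $r$.

Let $\mathcal L=\Delta_a-\xi^a\cdot D_a$, acting in the variable $a$. Then $\mathcal Ly=(Lu)(s,\xi^a)$ and $Dy=cp$. Equation (10) gives

$$\partial_sy-\delta(\sigma(y)k)=b(y)+\varepsilon\mathcal Ly+\sigma(y)\,k\cdot(\xi^a-\xi)-(1-c)\,\sigma'(y)\,k\cdot p .$$

Also $\mathcal LY=J\mathcal Ly+\varphi_{xx}(r,y)|p|^2$. By (18) and (6), we obtain $A=b(Y)+\varepsilon\mathcal LY+R$, where

$$|R|\le Ce^{C|r|}\Big\{|r|\big(\langle y\rangle+|k\cdot p|+\varepsilon\eta''(y)|p|^2\big)+|\dot v|\langle y\rangle+\langle y\rangle\,|k\cdot(\xi^a-\xi)|+\lambda^2|k\cdot p|\Big\}.$$

The variable $k\cdot(\xi^a-\xi)$ is centered Gaussian with variance at most $2\lambda^2|k|^2$. Using the independence of $r$, (13) and (17), we get

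$$\int_0^T\mathbf E|R|\,ds\le C\kappa_{n,m}+C_n\lambda. \tag{19}$$

*Step 3: the viscous term.* Fix $s$ and the sample point, and regard $w=Y_s-X_s$ as a function of $a$. For a.e. $s$ it belongs to $W^{2,p}(\mu)$ for all $p<\infty$. Hence $\mathcal Lw=0$ a.e. on $\{w=0\}$.

Let $\Pi$ be the formal adjoint of $\mathcal L$ applied to the density of $\mu$, divided by that density. It is a quadratic polynomial in $(\xi,a)$, and $\int\Pi\,d\mu=0$. By convexity, $\beta_\tau'(w)\mathcal Lw\le\mathcal L\beta_\tau(w)$. Integrating by parts and letting $\tau\to0$ gives

$$\int\Gamma(X-Y,-\mathcal LY)\,d\mu=\int\operatorname{sgn}(w)\,\mathcal Lw\,d\mu\le\int(|w|-|X|)\,\Pi\,d\mu\le\int|Y|\,|\Pi|\,d\mu .$$

A small multiple of $|\Pi|$ is exponentially integrable. So (17) gives $\mathbf E[|Y||\Pi|]\le C_{n,\lambda}$, uniformly in $\varepsilon$.

*Step 4: conclusion.* Average (7) over $a$ and use (19) and Step 3. Since $\mathbf E|Y_t-y_t|\le C\kappa_{n,m}$ by (6), we obtain

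$$\mathbf E|X_t-u(t,\xi^a)|\le e^{\ell t}\,\mathbf E|X_0-u_0(\xi^a)|+C\kappa_{n,m}+C_n\lambda+C_{n,\lambda}\,\varepsilon .$$

Let $\varepsilon\to0$ along the sequence defining $X^n$, and then let $\lambda\to0$. The second limit uses $\mathbf E|f(\xi^a)-f(\xi)|\to0$ for $f\in L^1$, which follows by approximating $f$ with bounded Lipschitz functions. ∎

## 6. Proof of Theorem 1

*Existence.* Proposition 6 with $m=n$ shows that the limit point $X^n$ is unique. With $n\le m<\infty$ it gives

$$\sup_tE|X^m_t-X^n_t|\le Cn^{-H}.$$

So $X^n$ converges in $C([0,T];L^1)$, at this rate, to a process $X$.

Fix $Z$ with vectors in $\bigcup_n\mathcal H_n$. By Lemma 1, the test processes $\varphi(B^n,Z)$ and their drifts converge to $\varphi(B,Z)$ and its drift. By stability and Lemma 2, $X$ is an entropy solution with initial value $u_0$.

Inequality (11) passes to the limit. The functions $u_0$ are dense in $L^1$, so the solution map extends continuously to all of $L^1$. By stability its values are entropy solutions, and they satisfy (a).

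*Uniqueness.* Let $X,\tilde X$ be entropy solutions with the same initial value. Proposition 6 with $m=\infty$ and $n\to\infty$ gives

$$E|X_t-\tilde X_t|\le2e^{\ell t}E|X_0-u_0|$$

for every $u_0$. Hence $X=\tilde X$. Entropy solutions remain so when $\mathcal H$ is enlarged, so uniqueness holds over every $\mathcal H$. This also completes the proof of (d).

*Proof of (b).* Write $X_s=X_s(\omega,\omega')$ according to the decomposition $\mathcal K\oplus\mathcal K^\perp$, and let $\omega''$ be an independent copy of $\omega'$. Over $\mathcal K\oplus\mathcal K^\perp\oplus\mathcal K^\perp$, both $X(\omega,\omega')$ and $X(\omega,\omega'')$ are entropy solutions on $[0,t]$, with the same noise and initial value. They coincide, so $X_t$ does not depend on $\omega'$.

Taking for $\mathcal K$ the original Hilbert space removes the enlargement made in (8).

*Proof of (c).* If $\sigma$ is bounded, (A) holds with $\theta=0$, so $\eta(x)=x^2/2$. For constant initial values the $L^2$ bound follows from (13) and Fatou's lemma. For bounded initial values it follows by comparison, using (a).

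For $H\ge\frac12$, the map $f\mapsto\int_0^tf\,dh$ is bounded from $L^2(0,t)$ to $\mathcal H$. Then (2) says exactly that $\int_0^t\sigma(X_s)\,dh_s$ lies in the domain of $\delta$, with divergence $X_t-X_0-\int_0^tb(X_s)\,ds$. ∎

By uniqueness, the solutions for different $T$ are consistent, and so define a solution on $[0,\infty)$.

## 7. Proof of Theorem 2

The idea is to block the flux across a hyperplane of Gaussian space, like a red light in a traffic model; compare [CG].

Let $X$ be the entropy solution. The constants $0$ and $1$ solve (10), so they are entropy solutions. By Theorem 1(a), entropy solutions that start in $[0,1]$ stay there.

Fix $0<t_0<t_1\le T$ with $E\sigma(X_{t_0})>0$, which holds for all small $t_0$. We construct a solution that equals $X$ on $[0,t_0]$ and differs from $X$ at time $t_1$. Applying this to consecutive terms of a sequence of times decreasing to $0$ gives infinitely many distinct solutions.

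Put $g=\operatorname{sgn}(H-\frac12)\,h_{t_0}$ if $H\ne\frac12$, and $g=h_T$ if $H=\frac12$. On $(t_0,T)$, the derivative $\dot g(t)$ equals $H|t^{2H-1}-(t-t_0)^{2H-1}|$ in the first case and $1$ in the second. In both cases it is positive.

Let $G=W(g)$. By (2), every $[0,1]$-valued solution $V$ on $[t_0,T]$ satisfies

$$E[f(G)(V_t-V_{t_0})]=\int_{t_0}^t\dot g(s)\,E[\sigma(V_s)f'(G)]\,ds,\qquad f\in C_b^\infty. \tag{20}$$

Fix $a\in\mathbb R$ and put $O=\{G>a\}$. Taking $f=1$, and then increasing functions $f$ that approximate $1_{(a,\infty)}$, we get

$$EV_t=EV_{t_0},\qquad E[1_OV_t]\ge E[1_OV_{t_0}]. \tag{21}$$

Apply Theorem 1 to the fractional Brownian motion $B_{t_0+\cdot}-B_{t_0}$. It gives $[0,1]$-valued solutions $V^-$ and $V^+$ on $[t_0,T]$ with

$$V^-_{t_0}=X_{t_0}1_{O^c}+1_O,\qquad V^+_{t_0}=X_{t_0}1_O .$$

By (21), $E[1_OV^-_t]\ge P(O)$ and $E[1_{O^c}V^+_t]\le0$. Hence $V^-_t=1$ on $O$ and $V_t^+=0$ on $O^c$.

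Define $X^a_t=V^-_t+V^+_t-1_O$. This process is $[0,1]$-valued and starts from $X_{t_0}$. Because $\sigma(0)=\sigma(1)=0$,

$$\sigma(X^a_t)=\sigma(V^-_t)+\sigma(V^+_t).$$

So $X^a$ satisfies (2) on $[t_0,T]$. Extended by $X$ on $[0,t_0]$, it is a solution on $[0,T]$. If $H\neq\frac12$, the event $O$ depends only on $B_{t_0}$, and $X^a$ is adapted by Theorem 1(b).

Finally, $E[1_OX^a_t]=EV_t^+$ is constant for $t\ge t_0$. Suppose that $X^a_{t_1}=X_{t_1}$ for every $a$. Then $E[1_{G>a}(X_{t_1}-X_{t_0})]=0$ for every $a$, and so $E[\arctan(G)(X_{t_1}-X_{t_0})]=0$. But (20) shows that this expectation is positive. Hence $X^a_{t_1}\neq X_{t_1}$ for some $a$. ∎

## 8. Proof of Theorem 3

Write $k^n_t=\dot h^n_t$. Consider the following property of a solution $X$ on $[0,T]$.

**(R)** $X_t\in\mathbb D^{1,1}$ for a.e. $t$, and $D_{k_t^n}X_t$ converges in $L^1(dt\,dP)$ to some $V_t$.

Regular solutions satisfy (R). Indeed, (9) gives $D_{k^n_t}X_t=\frac12\int_0^T\ddot\rho_n(t-s)D_sX_t\,ds$, and Lemma 1 allows dominated convergence.

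**A chain rule.** Assume (R). Let $Y=\varphi(B,Z)$ be a test process with vectors in $\bigcup_n\mathcal H_n$, and put $V^Y=\frac12\dot\rho\,\sigma(Y)+\varphi_x(B,Z)\nabla Z$. We claim that, for $\beta\in C^2$ with $\beta'$ and $\beta''$ bounded,

$$\tfrac d{dt}E\beta(X-Y)=E\big[\beta''(X-Y)\,(\sigma(X)-\sigma(Y))\,(V-V^Y)+\beta'(X-Y)\,(b(X)-A)\big] \tag{22}$$

in integrated form.

Let $E^n$ denote conditional expectation given $W|_{\mathcal H_n}$. By (2),

$$\partial_tE^nX=\delta\big(E^n[\sigma(X)]\,k^n\big)+E^nb(X).$$

The right side lies in $L^1(dt\,dP)$, by (R) and the boundedness of $\sigma$. Let $Y^n=\varphi(B^n,Z)$, with drift $A^n$ at level $n$, and put $w=E^nX-Y^n$. Gaussian integration by parts gives

$$\tfrac d{dt}E\beta(w)=E\big[\beta''(w)\,(E^n\sigma(X)-\sigma(Y^n))\,D_{k^n}w+\beta'(w)\,(E^nb(X)-A^n)\big].$$

Here $D_{k^n}w=E^nD_{k^n}X-D_{k^n}Y^n$ converges to $V-V^Y$ in $L^1(dt\,dP)$. Likewise $E^nb(X)-A^n$ converges to $b(X)-A$. The remaining factors are bounded and converge in measure. This proves (22).

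**Proof of (a).** Take $\beta=\beta_\tau$ from Lemma 3 and let $\tau\to0$. The first term in (22) vanishes by dominated convergence, and (4) follows. So every solution satisfying (R) is the entropy solution.

**Proof of (b).** Let $X$ be the entropy solution on $[0,\infty)$. It takes values in $[0,1]$. We first show that (R) fails on $[0,T]$ when $T$ is large.

Suppose (R) holds. Apply (22) with $Y\equiv0$, for which $A=V^Y=0$, and with

$$\beta(x)=\int_{x_0}^x\frac{x-y}{\sigma(y)+\tau}\,dy\qquad\text{on }[0,1].$$

The zeros of $\sigma$ at $0$ and $1$ are simple, so $\beta\le K$ on $[0,1]$, with $K$ independent of $\tau$ and $T$. Thus

$$\int_0^TE\Big[\frac{\sigma(X_t)}{\sigma(X_t)+\tau}\,V_t\Big]dt\le K .$$

By locality of $D$ on $\mathbb D^{1,1}$, we have $V_t=0$ on $\{X_t\in\{0,1\}\}$. Letting $\tau\to0$ gives $\int_0^TEV_t\,dt\le K$.

On the other hand, apply (2) to truncations of $F=W(k^n_t)$. This gives

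$$E\,D_{k^n_t}X_t=E[X_tW(k^n_t)]=\tfrac12\int_0^t\ddot\rho_n(t-s)\,E\sigma(X_s)\,ds .$$

Integrating in $t$ and letting $n\to\infty$, we obtain

$$H\int_0^T(T-s)^{2H-1}E\sigma(X_s)\,ds=\int_0^TEV_t\,dt\le K .$$

The function $E\sigma(X_s)$ is nonnegative, and it is positive near $0$. Since $H>\frac12$, the left side tends to infinity with $T$. So (R) fails for large $T$. By (a), there is then no regular solution.

It remains to show that (R) holds whenever $X_t\in\mathbb D^{1,1}$ for a.e. $t\le T$. Let $g\in\bigcup_n\mathcal H_n$, and let $F$ be a $C_b^\infty$ function of finitely many coordinates. Passing to the limit in (14) gives

$$|E[X_t\,\delta(Fg)]|\le C\|F\|_\infty\sup_{s\le T}|g(s)| .$$

Hence $E|D_gX_t|\le C\sup_s|g(s)|$ when $X_t\in\mathbb D^{1,1}$. Taking $g=k^n_t-k^m_t$ and using (9),

$$E|D_{k^n_t}X_t-D_{k^m_t}X_t|\le C\|\dot\rho_n-\dot\rho_m\|_\infty .$$

The right side tends to $0$ by Lemma 1, so (R) holds. ∎

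## 9. Proof of Theorem 4

The kernel $h_t(s)$ is continuous for $s>0$. It is nondecreasing and absolutely continuous in $t$, and $0\le h_t(s)\le Cs^{1/2-H}$. Consequently

$$d_{l,i}\ge0,\qquad\sum_ld_{l,i}=h_1^i,\qquad\sum_id_{l,i}^2\le N^{-2H}.$$

For $g\in L^2$ we have $\sum_i(g^i)^2\le|g|^2$ and $\max_i|g^i|\to0$.

*Step 1: contraction.* Write (5) as $\hat X_l=S_l\hat X_{l-1}+b(\hat X_{l-1})/N$, where

$$S_lF=F+\sum_id_{l,i}\big(\zeta_iE_i\sigma(F)+\Lambda(E_iF-F)\big).$$

For large $N$ we have $\Lambda\sum_id_{l,i}\le\Lambda N^{1/2-H}\le1$. Then each value of $S_lF$ is a nondecreasing function of the values of $F$. Also $ES_lF=EF$. As in [CT], it follows that

$$E(S_lF-S_lF')^+\le E\big[S_l(F\vee F')-S_lF'\big]=E(F-F')^+ .$$

So $S_l$ is a contraction in $L^1$.

Take a test process $Y$ whose vectors $g_1,\dots,g_q$ have $C^1$ paths. Write $Y_t=\Psi(t,G_t)$, where $G_t=(B_t,W(g_1),\dots,W(g_q))$. Define

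$$\hat G_l=(\hat B_l,W^N(g_1),\dots,W^N(g_q)),\qquad\hat Y_l=\Psi(l/N,\hat G_l),\qquad\hat A_l=N(\hat Y_l-S_l\hat Y_{l-1}).$$

The contraction property and the inequality $|x|\le|x-v|+\Gamma(x,v)$ give, by induction,

$$e^{-\ell l/N}E|\hat X_l-\hat Y_l|\le E|x_0-\hat Y_0|+\frac1N\sum_{j\le l}e^{-\ell j/N}\,[\hat X_j-\hat Y_j,\;b(\hat Y_{j-1})-\hat A_j]. \tag{23}$$

*Step 2: consistency.* Put $\Sigma=\sigma\circ\Psi$ and $\vartheta=(\frac12\dot\rho,\dot g_1,\dots,\dot g_q)$. In this step, $D\Psi$ and $D\Sigma$ denote gradients in the $q+1$ space variables. The drift (3) is $A_t=\mathcal A(t,G_t)$, where $\mathcal A=\partial_t\Psi+\vartheta\cdot D\Sigma$ is continuous. We claim that

$$\frac1N\sum_lE\Big|\hat A_l-\mathcal A\big(\tfrac{l-1}N,\hat G_{l-1}\big)\Big|\to0. \tag{24}$$

The derivatives of $\Psi$ and $\Sigma$ up to order two are bounded by $Ce^{C|w|}$, where $w$ is the first space variable. The variables $W^N(g)$ are sub-Gaussian with variance parameter $|g|^2$. Below, all functions are evaluated at $(\frac{l-1}N,\hat G_{l-1})$.

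Taylor's formula gives

$$\hat Y_l-\hat Y_{l-1}=\tfrac1N\partial_t\Psi+\Sigma\,(\hat B_l-\hat B_{l-1})+O_{L^1}(N^{-2H}).$$

These errors sum to $O(N^{1-2H})$, which tends to $0$.

Write $\hat G_{l-1}=\sum_i\nu_{l,i}\zeta_i$. Then $|\nu_{l,i}|\le\bar g^i$, where $\bar g=h_1+\sum_j|g_j|\in L^2(0,1)$, with absolute values taken pointwise. For $\Phi=\Psi$ or $\Phi=\Sigma$,

$$E_i\Phi-\Phi=-\zeta_i\,\nu_{l,i}\cdot D\Phi+O_{L^1}\big((\bar g^i)^2\big).$$

Since $\sum_{l,i}d_{l,i}(\bar g^i)^2\le\|\bar g\|_2^2\max_ih_1^i\to0$, we have, up to errors whose $L^1$ norms sum to $o(1)$,

$$S_l\hat Y_{l-1}-\hat Y_{l-1}=\Sigma\,(\hat B_l-\hat B_{l-1})-\sum_id_{l,i}\,\nu_{l,i}\cdot D\Sigma-\Lambda\sum_id_{l,i}\,\zeta_i\,\nu_{l,i}\cdot D\Psi .$$

The $L^1$ norms of the last term sum to at most $Cp_N(\bar g)$, where

$$p_N(g)=\sum_l\Big(\sum_id_{l,i}^2\,(g^i)^2\Big)^{1/2}.$$

This seminorm satisfies both $p_N(g)\le\sum_ih_1^i|g^i|\le\|g\|_2$ and $p_N(g)\le N^{1/2-H}\|g\|_\infty$. By density, $p_N(\bar g)\to0$.

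To prove (24), it remains to show that

$$\sum_l\Big|\sum_id_{l,i}\,\nu_{l,i}-\int_{(l-1)/N}^{l/N}\vartheta(t)\,dt\Big|\to0 .$$

Let $P_N$ be the projection onto step functions on the grid, so that $\sum_id_{l,i}g^i=\langle h_{l/N}-h_{(l-1)/N},P_Ng\rangle$. For the component corresponding to $g_j$, the sum is at most $\int_0^1h_1\,|P_Ng_j-g_j|$, which tends to $0$. For the first component it is at most

$$\int_0^1\!\!\int_0^t\partial_th_t(s)\,\big|P_Nh_{\lfloor Nt\rfloor/N}(s)-h_t(s)\big|\,ds\,dt .$$

This tends to $0$ by dominated convergence, with integrable majorant $C\,\partial_th_t(s)\,s^{1/2-H}$. So (24) holds.

*Step 3: identification of the limit.* By (23) and (24), $\sup_lE|\hat X_l|$ is bounded in $N$. Let $\mathbf W^N$ and $\mathbf W$ be the sequences of values of $W^N$ and $W$ on a fixed orthonormal basis. Lindeberg's theorem gives $\mathbf W^N\to\mathbf W$ in law.

Fix $t>0$, and let $\mathsf s$ be an independent uniform time in $[0,1]$. By tightness, every subsequence has a further subsequence along which both

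$$(\mathsf s,\mathbf W^N,\hat X_{\lceil N\mathsf s\rceil})\qquad\text{and}\qquad(\mathbf W^N,\hat X_{\lfloor Nt\rfloor})$$

converge in law. Using one additional independent uniform variable, represent the first limit as $(\mathsf s,\mathbf W,\bar X_{\mathsf s})$ for a measurable process $\bar X$. Redefine $\bar X$ at two times, so that $\bar X_0=x_0$ and $(\mathbf W,\bar X_t)$ is the second limit.

The set $\{h_s:0\le s\le1\}$ is compact, and $EW^N(g)^2\le|g|^2$. So the vectors $\hat G$ at the corresponding times converge to $G$ jointly with the variables above.

Write the sum in (23) as an expectation over $\mathsf s$, and use (24). The function $\Gamma$ is upper semicontinuous and is bounded by the modulus of its second argument, which is uniformly integrable here. The portmanteau theorem therefore gives (7) for $\bar X$ at time $t$, for all test vectors with $C^1$ paths.

Vectors in $\mathcal H_n$ have smooth paths. So, after the enlargement of Section 3, Proposition 6 applies with $m=\infty$ and $u_0=x_0$. Letting $n\to\infty$ gives $\bar X_t=X_t$.

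Hence $(\mathbf W^N,\hat X_{\lfloor Nt\rfloor})\to(\mathbf W,X_t)$ in law for each $t$. Each $X_t$ is a function of $\mathbf W$, so this determines every joint limit point for finitely many times. The theorem follows. ∎

## References

[BP] C. Bender, P. Parczewski, Approximating a geometric fractional Brownian motion and related processes via discrete Wick calculus, *Bernoulli* 16 (2010), 389–417.

[Bu1] R. Buckdahn, Skorohod stochastic differential equations of diffusion type, *Probab. Theory Related Fields* 93 (1992), 297–323.

[Bu2] R. Buckdahn, *Anticipative Girsanov transformations and Skorohod stochastic differential equations*, Mem. Amer. Math. Soc. 111 (1994), no. 533.

[CG] R. M. Colombo, P. Goatin, A well posed conservation law with a variable unilateral constraint, *J. Differential Equations* 234 (2007).

[CN] P. Cheridito, D. Nualart, Stochastic integral of divergence type with respect to fractional Brownian motion with Hurst parameter $H\in(0,\frac12)$, *Ann. Inst. H. Poincaré Probab. Statist.* 41 (2005).

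[CT] M. G. Crandall, L. Tartar, Some relations between nonexpansive and order preserving mappings, *Proc. Amer. Math. Soc.* 78 (1980).

[DHP] T. E. Duncan, Y. Hu, B. Pasik-Duncan, Stochastic calculus for fractional Brownian motion I. Theory, *SIAM J. Control Optim.* 38 (2000).

[Do] H. Doss, Liens entre équations différentielles stochastiques et ordinaires, *Ann. Inst. H. Poincaré B* 13 (1977).

[ELS] U. Erdoğan, G. J. Lord, R. B. Schieven, Numerical approximation of SDEs driven by fractional Brownian motion for all $H\in(0,1)$ using WIS integration, arXiv:2404.07013.

[Hu] Y. Hu, Itô type stochastic differential equations driven by fractional Brownian motions of Hurst parameter $H>1/2$, *Stochastics* 90 (2018); arXiv:1610.01137.

[HØ] Y. Hu, B. Øksendal, Wick approximation of quasilinear stochastic differential equations, in *Stochastic Analysis and Related Topics V*, Birkhäuser, 1996.

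[JM] Y.-J. Jien, J. Ma, Stochastic differential equations driven by fractional Brownian motions, *Bernoulli* 15 (2009), 846–870.

[Kr] S. N. Kruzhkov, First order quasilinear equations in several independent variables, *Math. USSR Sb.* 10 (1970).

[Ku] N. N. Kuznetsov, Accuracy of some approximate methods for computing the weak solutions of a first-order quasi-linear equation, *USSR Comput. Math. Math. Phys.* 16 (1976).

[Mi] Yu. S. Mishura, Quasi-linear stochastic differential equations with a fractional Brownian component, *Theory Probab. Math. Statist.* 68 (2004), 103–115.

[Nd] M. Ndaoud, Harmonic analysis meets stationarity: a general framework for series expansions of special Gaussian processes, *Bernoulli* 29 (2023).

[Nu] D. Nualart, *The Malliavin Calculus and Related Topics*, 2nd ed., Springer, 2006.

[Po] M. Portilheiro, Weak solutions for equations defined by accretive operators I, *Proc. Roy. Soc. Edinburgh A* 133 (2003).

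[PS] B. Perthame, P. E. Souganidis, Dissipative and entropy solutions to non-isotropic degenerate parabolic balance laws, *Arch. Ration. Mech. Anal.* 170 (2003).

[Sc] R. Scorolli, Wong–Zakai approximations for quasilinear systems of Itô's type stochastic differential equations driven by fBm with $H>1/2$, arXiv:2111.05230.

[Su] H. J. Sussmann, On the gap between deterministic and stochastic ordinary differential equations, *Ann. Probab.* 6 (1978).
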